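# The second selection exponent is $d+1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $\varepsilon\binom n{d+1}$ simplices spanned by $n$ points in general position in $\mathbb R^d$, we show that some point is interior to $\Omega_d(\varepsilon^{d+1}n^{d+1})$ of them. A construction shows that this is optimal up to a constant factor for every $d\ge2$ and every $\varepsilon\ge n^{-1/d}$. The best previous exponent for general $d$ was $d^5+O(d^4)$, and the optimal exponent was unknown even in the plane. It follows that $n$ points in $\mathbb R^d$ have $O(n^{d-1/d})$ halving hyperplanes, which improves the known bounds for all $d\ge4$.

## 1. Introduction

For $n\ge d+1$ and $0<\varepsilon\le1$, let $F_d(n,\varepsilon)$ be the largest integer with the following property. For any $n$ points in general position in $\mathbb R^d$ and any family of at least $\varepsilon\binom n{d+1}$ of the $d$-simplices they span, some point is interior to at least $F_d(n,\varepsilon)$ simplices of the family. The *second selection theorem* says that $F_d(n,\varepsilon)=\Omega_d(\varepsilon^{\beta}n^{d+1})$ for some $\beta=\beta(d)$.

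### Previous results

Alon, Bárány, Füredi and Kleitman [2] proved the theorem with $\beta=(4d+1)^{d+1}$, using the colored Tverberg theorem of Živaljević and Vrećica. The work of Blagojević, Matschke and Ziegler [5] lowers this to $(2d+2)^{d+1}$, and to $(d+1)^{d+1}$ when $d+2$ is prime. Rubin [17] obtained the first polynomial exponent,
$$\beta=(d^4+d)(d+1)+\delta\qquad\text{for every }\delta>0.$$

In the plane, the best lower bound was $\Omega(\varepsilon^3n^3/\log^2n)$, due to Eppstein [9] and Nivasch and Sharir [16], improving on Aronov et al. [3]. Eppstein gave the upper bound $O(\varepsilon^2n^3+\varepsilon n^2)$. Bukh, Matoušek and Nivasch [6] improved it by a factor $\log(1/\varepsilon)$ when $\varepsilon$ is not too small.

### New results

**Theorem 1.** *Fix $d\ge2$.*

* *(a) For all $n\ge d+1$ and $0<\varepsilon\le1$, we have $F_d(n,\varepsilon)=\Omega_d(\varepsilon^{d+1}n^{d+1})$.*
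* *(b) For $1/n\le\varepsilon\le1$, we have $F_d(n,\varepsilon)=O_d(\varepsilon^{d+1}n^{d+1}+\varepsilon n^d)$.*
* *(c) For $1/n\le\varepsilon\le1$, we have $F_2(n,\varepsilon)=\Theta(\varepsilon^3n^3+\varepsilon n^2)$.*

*In particular, $F_d(n,\varepsilon)=\Theta_d(\varepsilon^{d+1}n^{d+1})$ for $\varepsilon\ge n^{-1/d}$, and the optimal exponent is exactly $d+1$.*

We do not optimize the constants. For $d\ge3$ and $\varepsilon=o(n^{-1/d})$ we do not determine the order of $F_d$.

Part (a) follows from a theorem about continuous maps. For a family $E$ of $(d+1)$-sets, let $\partial E$ be the family of $d$-sets contained in members of $E$.

**Theorem 2.** *For every $d\ge1$ there is $c_d>0$ with the following property. Let $E$ be a finite nonempty family of $(d+1)$-sets, and let $X$ be the simplicial complex it generates. For every continuous map $f:X\to\mathbb R^d$, some point lies in the images of at least*
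$$c_d\left(\frac{|E|}{|\partial E|}\right)^{d+1}$$
*closed $d$-faces of $X$.*

**Corollary 3.** *For $d\ge3$, any $n$ points in general position in $\mathbb R^d$ span $O(n^{d-1/d})$ halving hyperplanes. The number of their $k$-sets is $O(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-1/d})$.*

*Proof.* A selection exponent $\beta$ in $\mathbb R^{d-1}$ gives $O(n^{d-1/\beta})$ halving hyperplanes in $\mathbb R^d$ ([4]; [15, Theorem 11.3.3]). A bound $O(n^{d-\alpha})$ for halving hyperplanes gives $O(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-\alpha})$ $k$-sets ([1]; [15, Theorem 11.1.1]). By Theorem 1(a) we can take $\beta=d$. ∎

For $d=4$ this improves Sharir's $O(n^{4-1/18})$ [18] to $O(n^{4-1/4})$. For $d\ge5$ it replaces Rubin's saving of about $d^{-5}$ in the exponent by $1/d$.

### Method and credits

We follow Gromov's chain homotopy proof of topological overlap [10] (see also [8]). That proof needs small coboundaries to have small fillings, which fails in a general complex $X$. We therefore construct a nonzero word $T$ of a tensor product code that is supported on $E$. Multiplication by $T$ sends cochains of $X$ into the cochain complex of the code, and we prove a filling lemma there.

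The word $T$ is a vector-valued analogue of the stresses of Kalai, Nevo and Novik [14]. The complex of a tensor code is the one used by Kalachev and Panteleev [13] to study product expansion (see also [7]). We need constants independent of the rate of the code, and we obtain them from a random matrix theorem of Haagerup and Thorbjørnsen. The covers in Lemma 8 are modeled on Talagrand's notion of a small family [19]. The exponential spacing in Section 6 is in the spirit of the stretched sets of [6].

Throughout, $D=d+1$. Vector spaces in Sections 2–4 are complex, and $A\le B$ means that $B-A$ is positive semidefinite.

## 2. The local codes

We use the following consequence of the work of Haagerup and Thorbjørnsen [11, 12].

**Theorem 4.** *Let $b_1,\dots,b_r$ be fixed rectangular matrices of equal size. Put $\alpha=\|\sum b_j^*b_j\|^{1/2}$ and $\beta=\|\sum b_jb_j^*\|^{1/2}$. Let $G_1,\dots,G_r$ be independent $N\times N$ matrices with independent centered complex Gaussian entries of variance $1/N$, and let $S_N=\sum b_j\otimes G_j$. Almost surely, as $N\to\infty$:*

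1. *$\limsup\|S_N\|\le\alpha+\beta$;*
2. *if $\sum b_j^*b_j=I$ and $\beta\le1$, then $\liminf\lambda_{\min}(S_N^*S_N)\ge(1-\beta)^2$.*

Here is how this form follows from [12, Theorem A and Section 9]. That result says that the norm of any polynomial in the $G_j,G_j^*$ with matrix coefficients converges almost surely to its norm on a free circular system. Such a system can be realized on Fock space as $\ell_j+(\ell'_j)^*$, where the creation operators $\ell_j,\ell'_j$ are isometries with mutually orthogonal ranges.

The limit of $S_N$ is thus $S'+S''$, where $S'=\sum b_j\otimes\ell_j$ and $S''=\sum b_j\otimes(\ell_j')^*$. We have $(S')^*S'=\sum b_j^*b_j\otimes I$ and $S''(S'')^*=\sum b_jb_j^*\otimes I$. Both claims follow from the triangle inequality and norm convergence for the polynomials $S_N^*S_N$ and $(\alpha+\beta)^2I-S_N^*S_N$.

**Lemma 5.** *Let $m\ge1$ be an integer, $V$ a finite set with $|V|\ge m$, and $Y$ a finite-dimensional Hilbert space. There are $N\ge1$ and linear maps $a_v:U\to W$ $(v\in V)$, where $U=\mathbb C^N$ and $W=\mathbb C^m\otimes U$, with the following properties.*

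*(a) $\sum_va_vU=W$.*

*(b) For all positive semidefinite operators $B_v$ on $Y$,*
$$\Big\|\sum_vB_v\otimes a_va_v^*\Big\|\le5\max\Big\{\max_v\|B_v\|,\ \frac1m\Big\|\sum_vB_v\Big\|\Big\}.$$

*(c) For all orthogonal projections $R_v$ on $Y$ with $\|\sum_vR_v\|\le m/16$, and all $\xi_v\in R_vY\otimes U$,*
$$\Big\|\sum_v(I\otimes a_v)\xi_v\Big\|^2\ge\frac14\sum_v\|\xi_v\|^2.$$

*Proof.* Let $e_1,\dots,e_m$ be the standard basis of $\mathbb C^m$. Take $a_v=m^{-1/2}\sum_{j}e_j\otimes G_{vj}$, with independent Gaussian matrices as in Theorem 4. Almost surely (a) holds, and $\max_v\|a_v\|\le3$ for all large $N$.

Fix a family $(B_v)$, normalized so that the maximum in (b) is $1$. Define $b_{vj}:Y^V\to Y\otimes\mathbb C^m$ by
$$b_{vj}(y)=m^{-1/2}B_v^{1/2}y_v\otimes e_j.$$
Then
$$\sum b_{vj}^*b_{vj}=\bigoplus_vB_v,\qquad\sum b_{vj}b_{vj}^*=\frac1m\sum_vB_v\otimes I,\qquad S_NS_N^*=\sum_vB_v\otimes a_va_v^*.$$
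By Theorem 4, the left side of (b) almost surely has limit superior at most $4$.

Next fix $(R_v)$ as in (c). Use the same maps with $B_v=R_v$, restricted to $\bigoplus_vR_vY$. Now $\sum b_{vj}^*b_{vj}=I$ and $\beta\le1/4$. Write $R=\bigoplus_v(R_v\otimes I)$ and $J\xi=\sum_v(I\otimes a_v)\xi_v$. Theorem 4 gives, almost surely,
$$\liminf\lambda_{\min}(RJ^*JR+I-R)\ge9/16,$$
whereas (c) only asks that this eigenvalue be at least $1/4$.

The normalized families $(B_v)$ and the admissible families $(R_v)$ form compact sets independent of $N$. When $\max_v\|a_v\|\le3$, the norm and the eigenvalue above are Lipschitz functions of these families, with constants independent of $N$. Apply the two limits to sufficiently fine finite nets. Since $4<5$ and $9/16>1/4$, almost surely (b) and (c) hold for all families simultaneously once $N$ is large. ∎

## 3. A filling lemma

Fix an integer $m\ge1$ and disjoint finite sets $V_1,\dots,V_D$, called *color classes*, each of size at least $m$.

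Put $Y_0=\mathbb C$. For $k=1,\dots,D$ in turn, apply Lemma 5 to $V_k$ and $Y_{k-1}$. This gives maps $a_v:U_k\to W_k$ for $v\in V_k$, and we put $Y_k=Y_{k-1}\otimes W_k$. Define the parity check $H_k$ and the code $C_k$ by
$$H_k:U_k^{V_k}\to W_k,\qquad H_k(u)=\sum_{v\in V_k}a_vu_v,\qquad C_k=\ker H_k.$$

Let $K_k$ consist of the subsets of $V_1\cup\dots\cup V_k$ with at most one element of each color, including the empty set. We call them *faces*. A family $\mathcal G\subseteq K_k$ *covers* a face if that face contains a member of $\mathcal G$. We call $\mathcal G$ **$\eta$-sparse** if
$$\sum_{\tau\in\mathcal G,\ \tau\supsetneq\rho}m^{-|\tau\setminus\rho|}\le\eta\qquad\text{for every }\rho\in K_k.\tag{1}$$
The union of an $\eta$-sparse family and an $\eta'$-sparse family is $(\eta+\eta')$-sparse.

### Operators attached to faces

For $\tau\in K_k$, let $L_\tau$ be the tensor product operator on $Y_k=W_1\otimes\dots\otimes W_k$ whose $i$th factor is $a_va_v^*$ if $\tau\cap V_i=\{v\}$, and is $I$ if $\tau$ misses $V_i$. For $w:K_k\to[0,\infty)$ put
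$$L_w=\sum_\tau w(\tau)L_\tau,\qquad\|w\|_*=\max_{\rho\in K_k}\sum_{\tau\supseteq\rho}w(\tau)m^{-|\tau\setminus\rho|}.$$

**Lemma 6.** $\|L_w\|\le6^k\|w\|_*$.

*Proof.* The case $k=0$ is trivial. For $k\ge1$, let $w'$ be the restriction of $w$ to $K_{k-1}$. For $v\in V_k$ and $\tau\in K_{k-1}$, put $w_v(\tau)=w(\tau\cup\{v\})$. Then
$$L_w=L_{w'}\otimes I+\sum_vL_{w_v}\otimes a_va_v^*.$$
By the definition of $\|\cdot\|_*$, each of $\|w'\|_*$, $\|w_v\|_*$ and $m^{-1}\|\sum_vw_v\|_*$ is at most $\|w\|_*$. Induction and Lemma 5(b) give $\|L_w\|\le(1+5)6^{k-1}\|w\|_*$. ∎

For $\mathcal G\subseteq K_k$, write $L_{\mathcal G}=\sum_{\tau\in\mathcal G}L_\tau$. Let $A(\mathcal G)\subseteq Y_k$ be its range, which is the sum of the ranges of these $L_\tau$. Let $\Pi_{\mathcal G}$ be the orthogonal projection onto $A(\mathcal G)$.

### The cochain complex

For $\tau\in K_k$, let $M_k(\tau)$ be the $k$-fold tensor product whose $i$th factor is $U_i$ if $\tau$ meets $V_i$, and is $C_i$ otherwise. Evaluation at $v\in V_i$ maps $C_i$ to $U_i$. These evaluations give compatible restriction maps $M_k(\rho)\to M_k(\tau)$ for $\rho\subseteq\tau$, written $c\mapsto c|_\tau$.

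Put $M_k^j=\bigoplus_{|\tau|=j}M_k(\tau)$. Note that the degree is the *number of vertices* of a face. For $\tau=\{v_0,\dots,v_j\}$, listed in color order, define
$$(\delta c)(\tau)=\sum_{r=0}^j(-1)^r\,c(\tau\setminus\{v_r\})|_\tau.$$
As usual, $\delta^2=0$. The extreme terms are $M_k^0=\bigotimes_{i\le k}C_i$ and $M_k^k=\bigotimes_{i\le k}U_i^{V_i}$. Define
$$\pi_k=H_1\otimes\dots\otimes H_k:M_k^k\to Y_k.$$
Since $C_i=\ker H_i$, we have $\pi_k\delta=0$.

The cochains supported on faces covered by $\mathcal G$ form a subcomplex $M_k^\bullet[\mathcal G]$. By Lemma 5(a), $\pi_k$ maps $M_k^k[\mathcal G]$ onto $A(\mathcal G)$.

Define constants depending only on $k$ by
$$\kappa_0=\eta_0=1,\qquad\kappa_k=25\cdot6^k\kappa_{k-1}^2,\qquad\eta_k=\min\Big\{\frac{\eta_{k-1}}2,\ \frac1{16\cdot6^{k-1}\kappa_{k-1}}\Big\}.$$

**Proposition 7 (filling lemma).** *If $\mathcal G\subseteq K_k$ is $\eta_k$-sparse, then:*

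*(i) $\Pi_{\mathcal G}\le\kappa_kL_{\mathcal G}$;*

*(ii) the following sequence is exact:*
$$0\to M_k^0[\mathcal G]\xrightarrow{\ \delta\ }\cdots\xrightarrow{\ \delta\ }M_k^k[\mathcal G]\xrightarrow{\ \pi_k\ }A(\mathcal G)\to0.$$

Only (ii) is used later. Part (i) carries the induction.

*Proof.* For $k=0$, the family is empty or equals $\{\emptyset\}$, and $\pi_0$ is the identity of $\mathbb C$. Both claims hold.

Let $k\ge1$. Abbreviate $\kappa=\kappa_{k-1}$, $U=U_k$, $W=W_k$ and $C=C_k$. For $v\in V_k$ put
$$\mathcal G'=\mathcal G\cap K_{k-1},\qquad\mathcal G_v=\{\tau\in K_{k-1}:\tau\cup\{v\}\in\mathcal G\}.$$
Both families are $\eta_k$-sparse, by (1) at $\rho$ and at $\rho\cup\{v\}$ respectively. The induction hypothesis therefore applies to $\mathcal G'$ and to $\mathcal G'\cup\mathcal G_v$. Put
$$A'=A(\mathcal G'),\qquad A_v=A(\mathcal G'\cup\mathcal G_v)\supseteq A'.$$
Let $R_v$ be the orthogonal projection of $Y_{k-1}$ onto $A_v\cap(A')^\perp$.

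*Step 1: independence.* Let $Q=I-\Pi_{\mathcal G'}$. Since $QL_{\mathcal G'}=0$, part (i) for $k-1$ gives
$$R_v=Q\,\Pi_{\mathcal G'\cup\mathcal G_v}\,Q\le\kappa\,Q(L_{\mathcal G'}+L_{\mathcal G_v})Q=\kappa\,QL_{\mathcal G_v}Q.\tag{2}$$
For $\rho\in K_{k-1}$, every face $\tau\cup\{v\}$ with $\tau\supseteq\rho$ strictly contains $\rho$. So (1) gives $\|\sum_v\mathbf 1_{\mathcal G_v}\|_*\le m\eta_k$. By (2) and Lemma 6,
$$\Big\|\sum_vR_v\Big\|\le\kappa\,6^{k-1}m\eta_k\le\frac m{16}.$$
Lemma 5(c) now shows that the map
$$\Lambda:\bigoplus_v(R_vY_{k-1}\otimes U)\to(A')^\perp\otimes W,\qquad\Lambda\xi=\sum_v(I\otimes a_v)\xi_v,$$
satisfies $\|\Lambda\xi\|\ge\|\xi\|/2$. In particular it is injective. Moreover,
$$A(\mathcal G)=A'\otimes W+\sum_vA(\mathcal G_v)\otimes a_vU=(A'\otimes W)\oplus\operatorname{ran}\Lambda,\tag{3}$$
and the last sum is orthogonal.

*Step 2: proof of (i).* Write $L=L_{\mathcal G}$ and $\Pi'=\Pi_{\mathcal G'}\otimes I$. Recall that
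$$L=L_{\mathcal G'}\otimes I+\sum_vL_{\mathcal G_v}\otimes a_va_v^*.$$
The nonzero eigenvalues of $\Lambda\Lambda^*=\sum_vR_v\otimes a_va_v^*$ are at least $1/4$. By (3) and (2),
$$\Pi_{\mathcal G}\le\Pi'+4\Lambda\Lambda^*\le\Pi'+4\kappa(I-\Pi')L(I-\Pi').$$
Since $\|\mathbf 1_{\mathcal G}\|_*\le1+\eta_k\le2$, Lemma 6 gives $\|L\|\le2\cdot6^k$. Hence
$$(I-\Pi')L(I-\Pi')\le2L+2\Pi'L\Pi'\le2L+4\cdot6^k\,\Pi'.$$
By induction, $\Pi'\le\kappa L_{\mathcal G'}\otimes I\le\kappa L$. Altogether,
$$\Pi_{\mathcal G}\le(9\kappa+16\cdot6^k\kappa^2)L\le\kappa_kL.$$

*Step 3: proof of (ii).* The cochains supported on faces that meet $V_k$ form a subcomplex. This gives a short exact sequence of complexes
$$0\to\bigoplus_vM_{k-1}^{\bullet-1}[\mathcal G'\cup\mathcal G_v]\otimes U\to M_k^\bullet[\mathcal G]\to M_{k-1}^\bullet[\mathcal G']\otimes C\to0.$$
By induction, the left complex has cohomology only in degree $k$, and $\pi_{k-1}$ identifies it with $\bigoplus_vA_v\otimes U$. Likewise, the right complex has cohomology only in degree $k-1$, equal to $A'\otimes C$.

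By the formula for $\delta$, the connecting map evaluates the factor $C$ at every $v\in V_k$, up to an overall sign. It is thus the inclusion
$$A'\otimes C\subseteq A'\otimes U^{V_k}\subseteq\bigoplus_vA_v\otimes U.$$
By the long exact sequence, $M_k^\bullet[\mathcal G]$ has cohomology only in degree $k$, equal to
$$\Big(\bigoplus_vA_v\otimes U\Big)\Big/(A'\otimes C).$$

It remains to show that $\pi_k$, which acts on this quotient as $I\otimes H_k$, is injective on it. Split
$$\bigoplus_vA_v\otimes U=(A'\otimes U^{V_k})\oplus\bigoplus_v(R_vY_{k-1}\otimes U).$$
The map $I\otimes H_k$ sends the first summand into $A'\otimes W$, with kernel $A'\otimes C$. On the second summand it equals $\Lambda$, which is injective with image in $(A')^\perp\otimes W$. So its kernel is exactly $A'\otimes C$. ∎

The next lemma supplies sparse families.

**Lemma 8.** *Let $0<\gamma\le1$, and let $S\subseteq K_D$ satisfy $\sum_{\tau\in S}(\gamma m)^{-|\tau|}<1$. Then some $\gamma$-sparse family $\mathcal G$ with $\emptyset\notin\mathcal G$ covers every face of $S$.*

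*Proof.* Among all families covering every face of $S$, choose $\mathcal G$ to minimize the cost $\sum_{\tau\in\mathcal G}(\gamma m)^{-|\tau|}$. Since $S$ is a candidate, the cost is less than $1$, so $\emptyset\notin\mathcal G$.

Fix a face $\rho$. Replacing all members that strictly contain $\rho$ by $\rho$ itself gives another cover. By minimality,
$$\sum_{\tau\in\mathcal G,\ \tau\supsetneq\rho}(\gamma m)^{-|\tau\setminus\rho|}\le1.$$
Since $m^{-j}\le\gamma(\gamma m)^{-j}$ for $j\ge1$, condition (1) holds with $\eta=\gamma$. ∎

## 4. Proof of Theorem 2

Choose $b=b(d)$ so that, in the barycentric subdivision of a cubical grid in $\mathbb R^d$, each simplex is a face of at most $b$ simplices, counting itself. Put $\gamma=\eta_D/b$.

**Proposition 9.** *Suppose that $E$ is $D$-partite and $|E|>m|\partial E|$ for an integer $m\ge1$. Then for every continuous $f:X\to\mathbb R^d$, some point lies in the images of at least $(\gamma m/2)^D$ closed $d$-faces.*

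This implies Theorem 2. A random coloring of the vertices gives a $D$-partite subfamily $E'$ with $|E'|\ge D!\,D^{-D}|E|$. Thus
$$\mu':=|E'|/|\partial E'|\ge D!\,D^{-D}|E|/|\partial E|.$$
If $\mu'\le2$, any point in the image of a $d$-face suffices. Otherwise apply the proposition to $E'$ with $m=\lceil\mu'\rceil-1\ge\mu'/2$.

*Proof of Proposition 9.* Suppose that every point lies in the images of fewer than $(\gamma m/2)^D$ closed $d$-faces.

*Step 1: pruning.* Pass to an inclusion-minimal subfamily with $|E|>m|\partial E|$, and to the complex $X$ it generates. Every member of $\partial E$ now lies in more than $m$ members of $E$. Otherwise, deleting those members would preserve the inequality.

In particular, the color classes $V_1,\dots,V_D$ have size greater than $m$, so Section 3 applies. Write $M^j=M_D^j$.

Every face $\tau\in X$ lies in at least $m^{D-|\tau|}$ members of $E$. To see this, start from one such member and choose anew its vertices outside $\tau$, one color at a time.

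For $x\in\mathbb R^d$, let $S_x$ be the set of nonempty faces $\tau\in X$ with $x\in f(\tau)$. Counting pairs $\tau\subseteq\sigma$ with $\tau\in S_x$ and $\sigma\in E$ gives
$$\sum_{\tau\in S_x}m^{D-|\tau|}\le2^D|S_x\cap E|<(\gamma m)^D.$$
Since $\gamma\le1$, it follows that
$$\sum_{\tau\in S_x}(\gamma m)^{-|\tau|}<1.\tag{4}$$

*Step 2: a codeword supported on $E$.* Put $\mathbb U=U_1\otimes\dots\otimes U_D$. An element of $M^0=C_1\otimes\dots\otimes C_D$ is a function $T:V_1\times\dots\times V_D\to\mathbb U$ such that
$$\sum_{v\in V_i}a_v\,T(\tau\cup\{v\})=0$$
for every $i$ and every face $\tau$ missing exactly the color $i$. Here $a_v$ acts on the $i$th tensor factor.

The functions supported on $E$ form a space of dimension $|E|\dim\mathbb U$. On this space, each $\tau\in\partial E$ imposes $m\dim\mathbb U$ linear equations, and the other $\tau$ impose none. Since $|E|>m|\partial E|$, there is a nonzero $T\in M^0$ supported on $E$. It satisfies $T|_\tau=0$ for all $\tau\notin X$.

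Orient the faces of $X$ by color order. For an ordinary simplicial cochain $u\in C^j(X;\mathbb C)$, define $uT\in M^{j+1}$ by
$$(uT)(\tau)=\begin{cases}u(\tau)\,T|_\tau,&\tau\in X,\\0,&\tau\notin X.\end{cases}$$
Then
$$\delta(uT)=(\delta u)T.\tag{5}$$
On faces of $X$, this follows from the definition of $\delta$. On any other face $\tau$, both sides vanish because $T|_\tau=0$.

*Step 3: discretizing $f$.* Let $Z$ be a closed cube containing $f(X)$. For $x\in Z$, the set
$$O_x=Z\setminus\bigcup_{\tau\in X\setminus S_x}f(\tau)$$
is relatively open and contains $x$. By Lebesgue's lemma there is $r>0$ such that every closed $r$-ball of $Z$ lies in some $O_x$.

Triangulate $Z$ by barycentrically subdividing a cubical grid whose cells have diameter at most $r$. Let $g$ be a simplicial approximation to $f$, defined on an iterated barycentric subdivision of $X$. Then $|g-f|\le r$ pointwise. Subdivision followed by $g$ induces a cochain map
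$$\psi:C^j(Z;\mathbb C)\to C^j(X;\mathbb C)$$
that preserves the constant $0$-cochain $\mathbf 1$. By (5), the maps
$$\Phi:C^j(Z;\mathbb C)\to M^{j+1},\qquad\Phi(u)=\psi(u)T,$$
commute with $\delta$.

Orient each simplex $z$ of $Z$, and let $z^*$ be its indicator cochain. Choose a vertex of $z$, and choose $x$ so that $O_x$ contains the $r$-ball about that vertex. If $\psi(z^*)(\tau)\ne0$, then $z\subseteq g(\tau)$. Hence $f(\tau)$ meets this ball, and so $\tau\in S_x$. By (4) and Lemma 8, there is a $\gamma$-sparse family $\mathcal G_z$, not containing $\emptyset$, that covers the support of $\Phi(z^*)$.

Put $\mathcal H_z=\bigcup_{y\supseteq z}\mathcal G_y$, where $y$ ranges over simplices of $Z$. This union has at most $b$ terms, so $\mathcal H_z$ is $\eta_D$-sparse. Also $\emptyset\notin\mathcal H_z$, and $\mathcal H_y\subseteq\mathcal H_z$ whenever $y\supseteq z$.

*Step 4: a null-homotopy.* For $j=d,d-1,\dots,0$ we construct linear maps $h:C^j(Z;\mathbb C)\to M^j$ satisfying
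$$\delta h(u)+h(\delta u)=\Phi(u),\qquad h(z^*)\in M^j[\mathcal H_z].\tag{6}$$
We start with $h=0$ on $C^{d+1}(Z;\mathbb C)=0$.

Let $z$ be a $j$-simplex, and put $c=\Phi(z^*)-h(\delta z^*)$. The cochain $\delta z^*$ is a signed sum of cochains $y^*$ with $y\supset z$. Hence $c\in M^{j+1}[\mathcal H_z]$.

* If $j=d$, then $z^*=\delta u$ for some $u$, since $Z$ is contractible. So $c=\delta\Phi(u)$, and therefore $\pi_Dc=0$.
* If $j<d$, then (6) in degree $j+1$ gives $\delta c=\Phi(\delta z^*)-\delta h(\delta z^*)=h(\delta\delta z^*)=0$.

In both cases, Proposition 7(ii) provides $h(z^*)\in M^j[\mathcal H_z]$ with $\delta h(z^*)=c$. Extending linearly completes the construction.

Since $\emptyset\notin\mathcal H_z$, we have $M^0[\mathcal H_z]=0$. So $h$ vanishes on $C^0(Z;\mathbb C)$, and (6) gives
$$\Phi(\mathbf 1)=\delta h(\mathbf 1)+h(\delta\mathbf 1)=0.$$
But $\Phi(\mathbf 1)$ takes the value $T|_{\{v\}}$ at each vertex $v$. Thus $T=0$, a contradiction. ∎

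## 5. From closed simplices to interiors: proof of Theorem 1(a)

The point given by Theorem 2 may lie on many boundaries. We remove this defect by averaging.

Let $E$ be a nonempty family of nondegenerate $d$-simplices with vertices in a finite set $P\subset\mathbb R^d$. Put $\mu=|E|/|\partial E|$, and let $\Delta$ be the largest number of these simplices whose interiors share a point. We prove that
$$\Delta\ge D^{-d}c_d\,\mu^D.\tag{7}$$
This implies Theorem 1(a), because in that setting
$$\mu\ge\varepsilon\binom n{d+1}\Big/\binom nd=\frac{\varepsilon(n-d)}{D}\ge\frac{\varepsilon n}{D^2}.$$

Divide $Q=[0,1]^d$ into $t^d$ equal subcubes, and let $\Gamma$ be the set of their centers. Let $\widetilde E$ consist of all sets $\{(p_1,g_1),\dots,(p_D,g_D)\}$ with $\{p_1,\dots,p_D\}\in E$ and $g_i\in\Gamma$. Then $|\widetilde E|/|\partial\widetilde E|=|\Gamma|\mu$.

For $\rho>0$, apply Theorem 2 to $\widetilde E$ and the map that is affine on faces and sends $(p,g)$ to $p+\rho g$. We obtain a point $x$ with
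$$\sum_{\sigma\in E}q_\sigma\ge c_d\mu^D.\tag{8}$$
Here, for $\sigma$ with vertices $p_1,\dots,p_D$, we write $q_\sigma$ for the probability that $x\in\operatorname{conv}\{p_i+\rho g_i\}_{i=1}^D$ when the $g_i$ are independent and uniform in $\Gamma$.

We claim that
$$q_\sigma\le D^d\operatorname{vol}\{g\in Q:x-\rho g\in\operatorname{int}\sigma\}+O(\rho+1/t).\tag{9}$$
In this claim and its proof, implied constants may depend on $\sigma$ and $d$, but not on $x$, $\rho$ or $t$.

Assume $q_\sigma>0$, and fix one convex combination $x=\sum\lambda_i(p_i+\rho g_i^0)$ with $g_i^0\in\Gamma$. Any other such combination $x=\sum\lambda_i'(p_i+\rho g_i)$ satisfies $\sum(\lambda_i-\lambda_i')p_i=O(\rho)$. Since $\sigma$ is nondegenerate, $\lambda_i-\lambda_i'=O(\rho)$ for all $i$. Therefore
$$x-\rho\sum\lambda_ig_i=\sum\lambda_i'p_i+O(\rho^2).$$
So, for a suitable constant $K$, the event defining $q_\sigma$ forces $\sum\lambda_ig_i$ to lie in the convex set
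$$B=\{g\in Q:\operatorname{dist}(x-\rho g,\sigma)\le K\rho^2\}.$$
The set $B$ is covered by the set in (9) together with $D$ slabs of width $K\rho$, one for each facet of $\sigma$. Its volume thus exceeds the volume in (9) by $O(\rho)$.

Choose $i$ with $\lambda_i\ge1/D$, and condition on all $g_j$ with $j\ne i$. The condition $\sum\lambda_jg_j\in B$ confines $g_i$ to a convex set $B'\subseteq Q$ of volume at most $D^d\operatorname{vol}B$. The subcubes centered in $B'$ lie in its $(\sqrt d/t)$-neighborhood. By Steiner's formula, this neighborhood has volume $\operatorname{vol}B'+O_d(1/t)$. This proves (9).

The volumes in (9) sum to at most $\Delta$ over $\sigma\in E$. By (8),
$$c_d\mu^D\le D^d\Delta+O_E(\rho+1/t).$$
Letting $\rho\to0$ and $t\to\infty$ proves (7). ∎

## 6. The construction: proof of Theorem 1(b) and (c)

Let $d\ge2$. Identify $\mathbb R^d$ with the hyperplane $\sum x_i=1$ in $\mathbb R^D$, and take indices modulo $D$. We place points along a cycle of edges of the standard simplex.

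For integers $\ell$ and $m$ with $1\le m\le\ell/2$, consider the $D(2\ell+1)$ distinct points
$$p_i(s)=\frac{e_i+2^se_{i+1}}{1+2^s},\qquad1\le i\le D,\quad s\in\{-\ell,\dots,\ell\}.$$
Let $E$ consist of the sets $\{p_1(s_1),\dots,p_D(s_D)\}$ with
$$1\le s_1+\dots+s_D\le m.\tag{10}$$
Every choice of $s_1,\dots,s_d$ with $|s_i|\le\ell/(2d)$ leaves $m$ admissible values of $s_D$. Hence
$$|E|\ge m\,(\ell/2d)^d.\tag{11}$$

**Lemma 10.** *Every point $x$ lies in the closed convex hulls of at most $(m+1)^D+3Dm(2\ell+1)^{d-1}$ members of $E$.*

*Proof.* Whenever $x_i,x_{i+1}>0$, put $y_i=\log_2(x_{i+1}/x_i)$. These numbers depend only on $x$.

Suppose that $x$ lies in the convex hull of the member of $E$ with parameters $s_1,\dots,s_D$. Then there are $\lambda_i\ge0$, not all zero, with
$$x_i=\lambda_i+2^{s_{i-1}}\lambda_{i-1}\qquad\text{for all }i.$$
Put $J=\{i:\lambda_i>0\}$. The support of $x$ is $J\cup(J+1)$. For each $i$ in this support, choose $\phi(i)\in\{i,i-1\}$ so that the term containing $\lambda_{\phi(i)}$ is at least $x_i/2$. Then $\phi(i)\in J$.

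*Case 1: $\phi$ is not injective.* Then $\phi(i)=\phi(i+1)=i$ for some $i$, so
$$x_i/2\le\lambda_i\le x_i,\qquad x_{i+1}/2\le2^{s_i}\lambda_i\le x_{i+1}.$$
Thus $|s_i-y_i|\le1$. There are at most $3D$ choices of $i$ and $s_i$. By (10), each leaves at most $m(2\ell+1)^{d-1}$ choices for the other parameters.

*Case 2: $\phi$ is injective.* Then $|J\cup(J+1)|\le|J|$, so $J$ contains every index. All $y_i$ are therefore defined, and $\sum y_i=0$. Since $\phi(i)=i$ forces $\phi(i+1)=i+1$, either $\phi(i)=i$ for all $i$ or $\phi(i)=i-1$ for all $i$.

In the first alternative, $\lambda_i\ge x_i/2$ and $2^{s_i}\lambda_i\le x_{i+1}/2$ for all $i$. So $s_i\le y_i$ for all $i$, which contradicts (10).

In the second alternative, both inequalities are reversed, so $s_i\ge y_i$ for all $i$. Since $\sum(s_i-y_i)\le m$, each $s_i$ lies in $[y_i,y_i+m]$. This leaves at most $(m+1)^D$ choices. ∎

*Proof of Theorem 1(b).* Since $\varepsilon n\ge1$, the bound is trivial for bounded $n$, so assume that $n$ is large. Take $\ell$ maximal with $D(2\ell+1)\le n$, and put
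$$m=\lceil\varepsilon n^D(2d/\ell)^d\rceil=\Theta_d(\varepsilon n).$$
If $m>\ell/2$, then $\varepsilon=\Omega_d(1)$ and the bound is again trivial. Otherwise (11) gives $|E|\ge\varepsilon\binom nD$, and Lemma 10 shows that each point lies in $O_d(\varepsilon^Dn^D+\varepsilon n^d)$ closed simplices of $E$.

Add unused points to reach $n$ points, and perturb all points slightly into general position. By compactness, a subfamily of closed simplices with empty intersection keeps an empty intersection under a sufficiently small perturbation. There are finitely many subfamilies, so the bound persists. ∎

*Proof of Theorem 1(c).* By (a) and (b), it remains to show that $F_2(n,\varepsilon)=\Omega(\varepsilon n^2)$. The angles of the triangles in a family $E$ sum to $\pi|E|$, so the angles at some vertex sum to at least $\pi|E|/n$. Some direction from that vertex therefore points into the interiors of at least $|E|/(2n)$ triangles. A point sufficiently close to the vertex in that direction is interior to all of them. ∎
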